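# Deciding algebraic relations among holonomic functions in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that one can decide in randomized polynomial time whether a polynomial, given by an arithmetic circuit, vanishes on a formal power series solution of a linear differential system over $\mathbb Q(x)$. The time is polynomial in the bit size of the data, the degree of the circuit and a bound for the local exponents. The dimension of the system is part of the input, and its singularities may be irregular. We obtain the same result for polynomial relations among values of $E$-functions. The test applies a random element of the differential Galois group to the solution. To produce this element, we construct in polynomial time a system with finite Galois group which meets every component of the original group, and we bound the height of its solutions.

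## Introduction

Let $\mathbf k=\mathbb Q(x)$ and $A\in\mathcal M_n(\mathbf k)$. The algebraic relations among the solutions of the system $[A]:Y'=AY$ are governed by its differential Galois group $G$. A principal reason for computing $G$, or its Lie algebra $\mathfrak g$, is to find out which relations hold. This paper shows that a proposed relation can be checked in polynomial time.

**Goal of the paper.** The matrix $A$ is written densely, with binary coefficients. It comes with an integer *exponent bound* $E$ (Definition 1.2). For a scalar operator, $E$ may be taken polynomial in the size of the operator and the largest modulus of its local exponents. A solution $y\in\mathbb Q[[x]]^n$ is given by its coefficients of order at most $E$, which determine it.

A polynomial $P\in\mathbb Z[x,Y_1,\dots,Y_n]$ is given by a circuit with gates $+,-,\times$, whose inputs are variables or integers. We let $d$ be its formal degree, all inputs having degree one. This covers formulas and determinants. The *input length* is the total bit size of the data plus $E+d$.

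**Theorem A.** *There is a randomized polynomial time algorithm which, given $A$, $E$, $y$ and $P$, decides whether $P(x,y(x))=0$. It always accepts a true identity, and rejects a false one with probability at least $1/2$.*

The origin may be an irregular singular point and $y$ may diverge. The method also applies to numbers.

**Theorem B.** *Suppose that the components of $y$ are $E$-functions in the sense of Siegel, and that $\alpha\in\mathbb Q^*$ is not a pole of $A$. For $P\in\mathbb Z[Y_1,\dots,Y_n]$, one can decide whether $P(y(\alpha))=0$ in randomized polynomial time, with the same one-sided error.*

Both theorems extend to number fields (Remark 6.2). They rest on the following description of $G$, viewed as a matrix group at an ordinary point $x_0\in\mathbb Z$.

**Theorem C.** *Given $A$, $E$ and $x_0$, one can compute in deterministic polynomial time a basis of $\mathfrak g$ and a system $[A_{\rm fin}]$ whose Galois group $\Gamma$ is a finite subgroup of $G$ with $G=\Gamma G^\circ$. The logarithms of $|\Gamma|$ and of the norms of its elements are polynomially bounded. Generators of $\Gamma$ can be computed to $b$ bits in time polynomial in $b$ and the input length.*

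These are complexity results: the degrees of our polynomial bounds are very large. Randomness cannot be removed from Theorem A without derandomizing ordinary polynomial identity testing, which is the case $y_i=e^{x^i}$.

**Zero tests for holonomic functions.** The standard test [Ze] builds a differential operator for $P(x,y)$ and checks initial conditions. The order of this operator can be about $\binom{n+d}{d}$, which is exponential when $n$ and $d$ both grow. The multiplicity estimates of Bertrand and Beukers [BB] are also exponential in this range; see [GJ] for related bounds on sums of series.

Zero tests for nonlinear equations go back to [DL] and are extended in [CFH]. For polynomial systems at a nonsingular point, Clemente [Cl] gives a doubly exponential algorithm. For algebraic series given by polynomial systems, a more succinct encoding than ours, the problem is in the counting hierarchy [BCNSW]. The relations among values of $E$-functions are computable [FR]. To our knowledge, no polynomial time algorithm was known for the problems of Theorems A and B.

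**Algorithms for differential Galois groups.** Compoint and Singer [CS] treated completely reducible systems. The first general algorithm is due to Hrushovski [Hr], and its degree bounds were studied in [Fe, AMP]. Van der Hoeven [Ho2] describes $G$ by a Lie algebra and finitely many numerical matrices, and Theorem C uses his format. Reduced forms give $\mathfrak g$ directly: see Barkatou, Cluzeau, Di Vizio and Weil [BCDW] for absolutely irreducible systems, and Dreyfus and Weil [DW] for reducible ones. These works do not give a polynomial bound in general.

**Why the Lie algebra is not enough.** A false identity may hold to exponentially high order at the origin. We show that a random Galois conjugate of it fails at polynomial order. This requires sampling all the components of $G$. It also requires an arithmetic lower bound, since the conjugate is only known numerically. The use of random conjugates in zero tests comes from Chen and Kao [CK] and Blömer [Bl], who treat radicals of rational numbers, where the group is known in advance.

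**Structure of the paper.** In §1 we fix conventions, prove the basic degree bounds and give examples. In §2 we show how to recognize logarithmic differentials on a curve in polynomial time. In §3 we construct $[A_{\rm fin}]$. In §4 we bound the height of its solutions and complete the proof of Theorem C. Theorem A is proved in §5 and Theorem B in §6.

## 1. Differential Galois Theory and Degree Bounds

### 1.1. Conventions

We write $\mathrm{poly}$ for a quantity bounded by a fixed polynomial in the input length. An object is *small* if its bit size is $\mathrm{poly}$. The following operations take polynomial time:

- linear algebra and factorization over number fields, over $\mathbf k$ and over their finite extensions, as well as lattice reduction and approximation of roots [LLL, Ka];
- finding the radical of a matrix algebra, or a regular element of a Lie algebra [GIR];
- computing Puiseux expansions [Ch], and hence residues and Riemann–Roch spaces.

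A bounded number of rounds of these operations keeps the data small. When the number of rounds is unbounded, we control the sizes separately.

Let $\nu$ be a place of $\overline{\mathbb Q}$. We write $X\ll Y$ if $X\le C_\nu Y$, where $C_\nu=\Delta$ for $\nu$ archimedean and $C_\nu=|\Delta|_\nu^{-1}$ otherwise. Here $\Delta$ is a small positive integer independent of $\nu$. We write $X\asymp Y$ if $X\ll Y\ll X$. The absolute logarithmic height is denoted by $h$.

### 1.2. Differential Galois Theory

We refer to [PS] for this subsection. Let $Y$ be the fundamental matrix with $Y(x_0)=\mathrm{Id}$. Its Zariski closure $Z\subset \mathrm{GL}_{n,\mathbf k}$ is a right torsor under the Galois group $G\subset \mathrm{GL}_{n,\mathbb Q}$.

Let $V$ be a $G$-stable subspace of a tensor construction on $\mathbb Q^n$. We denote by $V^\natural$ the space of $\mathbf k$-rational vectors in the span of $zV$, where $z$ is any point of $Z$. The spaces $V^\natural$ are exactly the differential submodules. The connection is $\nabla X=X'-AX$ on vectors and $\nabla X=X'-[A,X]$ on matrices.

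**Lemma 1.1.** *Let $N$ be a connected normal subgroup of $G$, with Lie algebra $\mathfrak n$, and let $B\in\mathfrak n^\natural$ be regular at $x_0$. The torsor $Z_1$ and the group $G_1$ of $[A-B]$ satisfy $Z_1\subset Z$, $G_1\subset G$ and $G=G_1N$.*

*Proof.* Write the normalized fundamental matrix of $[A-B]$ as $Yu$. Then $u'u^{-1}=-Y^{-1}BY$ has coefficients in $\mathfrak n$, so $u$ is a point of $N$. Hence $Z_1\subset Z$ and $G_1\subset G$. The closed set $Z_1N$ contains $Y$, so it equals $Z$. ∎

### 1.3. The Exponent Bound

Let $s\in\mathbb P^1(\overline{\mathbb Q})$, with local parameter $t$. Let $\mathcal K$ be the field of Puiseux series in $t$ over $\overline{\mathbb Q}$, with valuation $v$. For $F\in\mathrm{GL}_n(\mathcal K)$ put $\ell(F)=\max(-v(F),-v(F^{-1}))$.

There is a formal fundamental matrix $\widehat Y=Ft^\Lambda e^\Theta$, with $F\in\mathrm{GL}_n(\mathcal K)$ and $\Lambda$ constant and commuting with the exponential part $\Theta$. We move rational powers of $t$ into $F$ so that every eigenvalue of $\Lambda$ has trace zero over $\mathbb Q$.

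**Definition 1.2.** An integer $E$ is an *exponent bound* for $[A]$ if $\ell(F)\le E$ at every point $s$.

The algebra generated over $\mathcal K$ by $\log t$, the exponentials, and the powers $t^\lambda$ with $\lambda$ of trace zero has a $\mathcal K$-homomorphism $\epsilon$ to $\mathcal K$. It sends $\log t$ to $0$ and the other generators to $1$. After a constant change of basis, $\widehat Y$ is a generic point of $Z$ over $\overline{\mathbb Q}(x)$. Therefore
$$F=\epsilon(\widehat Y)\in Z(\mathcal K).$$
Every solution in $\mathcal K^n$ has the form $\widehat Yy_0=Fy_0$ with $y_0$ constant. Having a polynomial exponent bound is preserved by tensor constructions of bounded degree, by gauge transformations of polynomial degree, and by passing to the diagonal blocks of a block-triangular system.

If $u'/u\in\overline{\mathbb Q}(x)$, put $\operatorname{ord}_su=v(\epsilon(u))$. This is the normalized trace of the residue of $du/u$, so
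$$\sum_s\operatorname{ord}_su=0.\tag{1}$$

**Lemma 1.3.**

1. *Every submodule has a basis of polynomial vectors of degree $\mathrm{poly}$, independent at every finite point.*
2. *If $0\neq X\in\mathcal K^n$, then $|v(X)|\le E$ or $v(X)\ge v(\nabla X)-2E-1$.*
3. *Let $\mathcal O=\mathbb Q[x,1/q]$, where $q$ is the denominator of $A$. Every element of $\mathcal O^n$ is congruent modulo $\nabla\mathcal O^n$ to one whose poles, including $\infty$, have order at most some $b_0=\mathrm{poly}$.*

*Proof.* (1) Let $V$ have dimension $r$. The exterior product of a basis of $YV$ is $up$, where $p$ is a vector of coprime polynomials and $u'/u$ is rational. Applying $\epsilon$ gives $\operatorname{ord}_su\ge-rE$ at the finite poles of $A$, and $\operatorname{ord}_\infty u\ge\deg p-rE$. Elsewhere the order is zero. By (1), $\deg p\le\mathrm{poly}$. The degrees of a minimal polynomial basis of $V^\natural$ add up to $\deg p$.

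(2) In the basis $F$ the connection is $dt/dx$ times $\partial_t-\Lambda/t-\partial_t\Theta$. No eigenvalue of $\Lambda$ is a nonzero rational number. So this last operator lowers every nonzero valuation by at least one.

(3) The same operator is surjective modulo $t^{-1}\overline{\mathbb Q}^n$. Given $f\in\mathcal O^n$, we thus find at each singular point, and at $\infty$, a vector $X_s$ with $v(f-\nabla X_s)\ge-E-1$. We may keep only the integral powers of $t$ in $X_s$. Subtract from $f$ the image under $\nabla$ of the sum of the polar parts of the $X_s$. This proves the claim over $\overline{\mathbb Q}$, and it descends by linearity. ∎

The next lemma uses the Wronskian argument of [BB].

**Lemma 1.4.** *In a tensor construction of bounded degree, one can compute in polynomial time the linear span of the image of $G$, the rational solutions, and $V^\natural$ for any small $G$-stable $V$.*

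*Proof.* It suffices to treat $[A]$ itself. Rational solutions have poles of order at most $E$, so they are found by linear algebra.

Let $b=\mathrm{poly}$. The functions $x^jY_{il}$ with $j\le b$ span a $G$-stable space. The Wronskian $u$ of a basis of this space therefore has a rational logarithmic derivative. It is a polynomial of degree $\mathrm{poly}$ in the entries of $Y$. The coefficients of this polynomial have poles of order $\mathrm{poly}$, located at $\infty$ and at the poles of $A$. Hence $\operatorname{ord}_su\ge-\mathrm{poly}$ at these points and $\operatorname{ord}_su\ge0$ elsewhere. By (1), $\operatorname{ord}_{x_0}u\le\mathrm{poly}$.

So a nonzero element of the space vanishes at $x_0$ to order at most $\mathrm{poly}$. All linear relations of degree at most $b$ among the entries of $Y$ can thus be read from a small truncation of $Y$.

The $\mathbf k$-linear relations among these entries form a differential module. By Lemma 1.3(1), we obtain a basis of it if $b$ is large enough. Its values at $x_0$ span the linear forms vanishing on $G$. Likewise, $V^\natural$ is the common kernel of the polynomial rows of degree at most $b$ which annihilate $YV$. ∎

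### 1.4. Three Examples

**Example 1.5.** Let $y_i=(1+ix)^{1/2}$ for $1\le i\le n$. Some nonzero multilinear expression in the $y_i$ vanishes at $0$ to order at least $2^n-1$. However, the product of its $2^n$ conjugates is a nonzero polynomial of degree at most $n2^{n-1}$. On average, a conjugate vanishes to order at most $n/2$. Proposition 5.2 extends this observation to all systems.

**Example 1.6.** The matrix $\frac Nx\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ has size $O(\log N)$ and exponent bound $0$. Its monodromy has norm $e^{2\pi N}$. So we cannot use the monodromy of $[A]$ itself to represent the components of $G$.

**Example 1.7.** Let $A=\left(\begin{smallmatrix}1+N/x&0\\1&0\end{smallmatrix}\right)$ and $x_0=1$. Write $\int x^Ne^xdx=p_N(x)e^x$. Then $\mathfrak g$ is spanned by $\left(\begin{smallmatrix}1&0\\p_N(1)&0\end{smallmatrix}\right)$, and $|p_N(1)|\sim N!/e$. So the running time in Theorem C cannot be polynomial in $\log E$.

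## 2. Logarithmic Differentials on a Curve

Let $C$ be the smooth projective curve of a small finite extension of $\mathbf k$. A differential is *logarithmic* if it is a rational multiple of some $df/f$. By taking norms, this notion is unchanged under finite extensions of the function field. We need the following result to find the central torus of a Galois group.

**Proposition 2.1.** *Given small differentials on $C$, one can compute in polynomial time the space of their logarithmic $\mathbb Q$-linear combinations. If $\eta$ is small and logarithmic, then $N\eta=df/f$ for some $f\in\overline{\mathbb Q}(C)$ and some small integer $N\ge1$.*

The proof uses the canonical height on the Jacobian $J$. This height is computed in polynomial time in genus two in [MS], and by intersection theory in general in [BHM]. We need uniformity in the genus, but a coarse approximation will suffice.

Extend the constant field to a small number field $K$ over which $C$ has a point $p_0$ where $x$ is finite and unramified. Let $g$ be the genus, $\mu$ the degree of $x$, and $D_\infty$ its polar divisor. Lemmas 2.2 and 2.3 are only needed when $J\ne0$, so we assume $\mu\ge2$. Fix the least $a$ with $a\mu\ge2g+1$.

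Put $V_j(-D)=H^0(jD_\infty-D)$ and $V_j=V_j(0)$. All indices $j$ and all degrees of divisors will be $\mathrm{poly}$. Small bases of the $V_j$ define norms at each place, and heights of vectors and subspaces. For $D$ effective, let $h(D)=\sum_{p\in D}h(x(p))$. For $f\in V_j$, let $\|f(p)\|=|f(p)|/\max(1,|x(p)|)^j$. The basis elements satisfy small integral equations, so $\|f(p)\|\ll\|f\|$.

### 2.1. Local Inequalities

In the next lemma, functions and points are defined over $\overline{\mathbb Q}$ and may have any height.

**Lemma 2.2.**

1. *$\|f_1f_2\|\asymp\|f_1\|\|f_2\|$.*
2. *If $0\neq f\in V_j$, then $h(\operatorname{div}f+jD_\infty)=\mu h(f)+O(\mathrm{poly})$.*
3. *There is a function $\lambda$ on pairs of points with the following property. If $D=p_1+\dots+p_r$ is reduced and disjoint from $D_\infty$, and $j\ge ar$, then*
$$h(V_j(-D))=j\,h(D)+\sum_{i<l}\lambda(p_i,p_l)+O(\mathrm{poly}).$$

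*Proof.* (1) Normalize $f_i\in V_{j_i}$ to have norm one, and let $f_{i,k}$ be its Taylor coefficients at $p_0$. The coefficients with $k\le j_i\mu$ determine $f_i$ through a small linear map, so one of them is $\gg1$. Those with $k\le m=(j_1+j_2)\mu$ are all $\ll1$.

At a finite place, take $\rho=C_\nu^{-2}$. The first index $k_i\le m$ maximizing $|f_{i,k}|\rho^k$ is then at most $j_i\mu$. The coefficient of order $k_1+k_2$ in $f_1f_2$ has absolute value $|f_{1,k_1}f_{2,k_2}|\gg1$.

At an infinite place, choose $\rho<C_\nu^{-2}$ so that, for each $i$, one term $|f_{i,k}|\rho^k$ is at least $m+2$ times every other. Each pair of terms excludes an interval of length at most $2\log(m+2)$ for $\log\rho$. We may therefore take $\rho\ge2^{-\mathrm{poly}}$, and the same argument applies up to a factor $2$. The upper bound is clear.

(2) Let $Nf$ be the norm of $f$ to $\overline{\mathbb Q}[x]$. Its roots are the finite $x$-coordinates of the points of $\operatorname{div}f+jD_\infty$, so it suffices to show $\|Nf\|\asymp\|f\|^\mu$. Put $f^\sharp=Nf/f$. The cofactor formula gives $\|f^\sharp\|\ll\|f\|^{\mu-1}$, and hence the upper bound. Since $(f^\sharp)^\sharp=(Nf)^{\mu-2}f$, part (1) gives
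$$\|Nf\|^{\mu-2}\|f\|\ll\|f^\sharp\|^{\mu-1}\asymp(\|Nf\|/\|f\|)^{\mu-1}.$$
This is the lower bound.

(3) On $C\times C$, write $\mathcal O(j,j)=\mathcal O(jD_\infty)\boxtimes\mathcal O(jD_\infty)$ and let $\Delta_C$ be the diagonal. The bundles $\mathcal O(a,a)(-\Delta_C)$ and $\mathcal O(a,a)(\Delta_C)$ are globally generated. For the first, use that $aD_\infty$ is very ample. For the second, restrict to $\Delta_C$ and use $H^1(\mathcal O(a,a))=0$.

Let $(\alpha_i)$ and $(\beta_l)$ be bases of their sections. The $\alpha_i$ and the $(x(p)-x(p'))\beta_l(p,p')$ are defined by small linear conditions in $V_a^{\otimes2}$ and $V_{a+1}^{\otimes2}$, so we take them small.

Three general combinations of the $\alpha_i\beta_l$ have no common zero. Their Koszul complex shows that the $\alpha_i\beta_l$ generate $H^0(\mathcal O(7a,7a))$. Express the four monomials $x(p)^ix(p')^l$, with $i,l\in\{0,7a\}$, in this way with small coefficients. Putting $\delta(p,p')=\max_i\|\alpha_i(p,p')\|$, we get
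$$1\ll\delta(p,p')\max_l\|\beta_l(p,p')\|.\tag{2}$$

We claim that
$$\sup_{f\in V_j(-p_1-\dots-p_{l-1})}\frac{\|f(p_l)\|}{\|f\|}\asymp\prod_{i<l}\delta(p_i,p_l).\tag{3}$$
For the lower bound, take a product of functions $\alpha(p_i,\cdot)$ and a suitable power of $x$. For the upper bound, suppose that $f(p)=0$. Then $\beta(p,\cdot)f\in V_{j+a}$. Applying (1) to its product with $x(p)-x$ shows that its norm is $\ll\max(1,|x(p)|)^a\|f\|$. Do this for $p_1,\dots,p_{l-1}$ in turn, evaluate at $p_l$, and use (2).

Finally, $h(V_j(-D))$ is the height of the exterior product of the evaluation forms at the $p_l$. Its norm is the product over $l$ of the norms of these forms on the spaces in (3). Summing over the places gives the formula. ∎

### 2.2. A Coarse Canonical Height

Let $e=3a$. We represent $c\in J(K)$ by $V_{2e}(-D)$, where $D$ is effective of class $eD_\infty+c$. Linear algebra, as in [KM], then gives the other spaces $V_j(-D)$, representatives of sums and differences, and functions realizing the linear equivalences.

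**Lemma 2.3.** *There is a quadratic form $\hat h\ge0$ on $J(K)$ with the following properties. A class with a small representative has $\hat h\le\mathrm{poly}$. From any representative of $c$, in time polynomial in its size, one can compute $\hat h(c)$ up to an error $O(\mathrm{poly})$ independent of $c$. One can also compute a representative of size $\mathrm{poly}\cdot(1+\hat h(c))$.*

*Proof.* For $j\ge2e$ and $D$ effective of degree $e\mu$, put
$$q_j(D)=h(V_j(-D))-\frac{\dim V_j(-D)}{\mu}\,h(D).$$
Suppose $D\sim D'$. Choose $f,f'\in V_j$ with zero divisors $D+D''$ and $D'+D''$. Then $f'V_j(-D)=fV_j(-D')$. Parts (1) and (2) of Lemma 2.2 give $q_j(D)=q_j(D')+O(\mathrm{poly})$. Up to this error, $q_j$ is a function on $J(\overline{\mathbb Q})$.

Let $j_1=ae\mu$ and $q=q_{j_1}$. Given $c_1,c_2,c_3$, choose six reduced divisors $D_i^{\varepsilon}$ of classes $aD_\infty+\varepsilon c_i$, for $\varepsilon\in\{0,1\}$. Take them disjoint from each other and from $D_\infty$. By Lemma 2.2(3), $q(D_1^{\varepsilon_1}+D_2^{\varepsilon_2}+D_3^{\varepsilon_3})$ is, up to $O(\mathrm{poly})$, a sum of terms involving at most two of the $\varepsilon_i$. Hence
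$$\sum_{\varepsilon}(-1)^{\varepsilon_1+\varepsilon_2+\varepsilon_3}q(\varepsilon_1c_1+\varepsilon_2c_2+\varepsilon_3c_3)=O(\mathrm{poly}).$$
Also $q(0)=O(\mathrm{poly})$. Taking $c_3=-c_2$, we see that $q^+(c)=\frac12(q(c)+q(-c))$ satisfies the parallelogram law up to $O(\mathrm{poly})$. Tate's limit $\hat h(c)=\lim4^{-k}q^+(2^kc)$ is therefore a quadratic form within $O(\mathrm{poly})$ of $q^+$.

The function $q^+$ can be computed up to $O(\mathrm{poly})$. Indeed, heights of subspaces are given by covolumes of lattices, and $h(D)=h(V_{j_1+1}(-D))-h(V_{j_1}(-D))+O(\mathrm{poly})$.

For $j>2e$, multiplication by $1$ and $x$ gives an exact sequence
$$0\to V_{j-1}(-D)\to V_j(-D)^2\to V_{j+1}(-D)\to0.$$
The second map has norm $\ll1$, so $q_{j+1}+q_{j-1}\le2q_j+\mathrm{poly}$. Since $q_{j_1+1}=q_{j_1}+O(\mathrm{poly})$, we deduce $q_{2e}\le q+\mathrm{poly}$.

Now let $D$ be defined over $K$, and put $m=\dim V_{2e}(-D)$. Lattice reduction finds $0\ne f\in V_{2e}(-D)$ with $h(f)\le h(V_{2e}(-D))/m+\mathrm{poly}$. The remaining zeros of $f$ form a divisor $D'$ representing $-c$, and
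$$0\le h(D')\le\frac\mu m\,q(c)+\mathrm{poly}.$$
Thus $q\ge-\mathrm{poly}$ on $J(K)$. It follows that $\hat h\ge0$ and $q(\pm c)\le2\hat h(c)+\mathrm{poly}$. So $V_{2e}(-D')$ has height $\mathrm{poly}\cdot(1+\hat h(c))$. Performing this step twice gives the required representative. ∎

### 2.3. Linear Relations on the Jacobian

**Lemma 2.4.** *Given small representatives of $c_1,\dots,c_r\in J(K)$, one can compute in polynomial time all linear relations among them in $J(K)\otimes\mathbb Q$. The torsion subgroup of $J(K)$ has order at most $2^{\mathrm{poly}}$.*

*Proof.* Every class with $\hat h\le1$ has a small representative, so there are at most $2^{\mathrm{poly}}$ such classes. This bounds the torsion. By Blichfeldt's lemma, it also shows that independent points among the $c_i$ span a lattice of covolume at least $2^{-\mathrm{poly}}$. The same holds after adjoining a dependent point. So each $c_i$ is either at distance at least $2^{-\mathrm{poly}}$ from the real span of the previous ones, or a combination of them with small rational coefficients.

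Let $L$ be a large constant times $r^4$. Put $|c|=\hat h(c)^{1/2}/R$. We take $R=\mathrm{poly}$ so large that $|c_i|\le1$ and Lemma 2.3 gives scalar products within $1/L$. All points below have norm $O(L)$, so we can keep their representatives small. We also record each as an integer combination of the $c_i$.

Suppose we have found $k$ independent points. Let $\mathcal E_i$ be the real span of the first $i$ of them, and let $e_1,\dots,e_k$ be an orthonormal basis adapted to this flag. We maintain a table of points $t_{i,m}\in\mathcal E_i$, for $1\le m\le L$, such that
$$\langle t_{i,m},e_i\rangle=m\beta_i\ \text{ with }1\le\beta_i\le3,\qquad|\langle t_{i,m},e_j\rangle|\le2\ \text{ for }j<i.$$
The direction of $t_{i,L}$ is within $O(\sqrt r/L)$ of $e_i$. So we can measure $\beta_i$, and the $k$ coordinates of any point of norm $O(r^{3/2})$, with error $O(r^2/L)$.

A point of norm $O(\sqrt r)$ with coordinates at most $4$ in absolute value can now be *reduced* to one with coordinates at most $2$. For $i=k,\dots,1$, add or subtract at most one $t_{i,m}$. The coordinates stay below $4+2r$ during this process. The same procedure works if the point has in addition a component of norm $O(L)$ orthogonal to $\mathcal E_k$, since that component does not affect the measurements.

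Let $c$ be the next input point. Start from $z=c$, and repeatedly double and reduce. Each round doubles the distance from $z$ to $\mathcal E_k$, and we can measure the square of this distance within $1/10$.

If the measured value exceeds $3/2$, we stop. The distance then lies in $[1,3]$. We extend the table by $t_{k+1,1}=z$, and let $t_{k+1,m+1}$ be the reduction of $t_{k+1,m}+z$.

If this has not happened after $l=\mathrm{poly}$ rounds, then $c\in\mathcal E_k$. Since $z$ is bounded, its recorded expression gives the coefficients of $c$ within $2^{-l+\mathrm{poly}}$. Continued fractions recover them exactly.

Each extension of the table adds only $\mathrm{poly}$ bits to the recorded integers, so they stay small. ∎

*Proof of Proposition 2.1.* Let $p_i$ run through the closed points which are poles of the given differentials, and put $D_i=p_i-(\deg p_i)p_0$. The residue divisor of a logarithmic combination is a rational multiple of a divisor $D=\sum n_iD_i$ of torsion class. Conversely, such a $D$ is the residue divisor of a unique logarithmic differential $\eta(D)$. The last assertion of the proposition thus follows from the torsion bound.

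We identify differentials with their first $\mathrm{poly}$ Laurent coefficients at $p_0$. By Lemma 2.4 and linear algebra, it remains to compute $\eta(D)$ when the $n_i$ are small.

Run through the divisors $\sum\lfloor2^jn_i\rfloor D_i$ by doubling and adding, with $j$ going from $-\mathrm{poly}$ to some $l\ge0$. Each differs from $2^jD$ by a combination with bounded coefficients, so its class has $\hat h\le\mathrm{poly}$. Using Lemma 2.3 at each step, we obtain
$$2^lD=D'+\sum_j m_j\operatorname{div}f_j,$$
where the sizes of $D'$ and the $f_j$ are $\mathrm{poly}$, independently of $l$.

Apply this with $l=0$ to $ND$, where $N$ is the order of the class of $D$. Then $D'$ is principal, so $\eta(D)$ is small. For the same reason $\eta(D')$ is small for every small $D'$ of torsion class. We do not need to know $N$: the differential $2^{-l}\sum m_j\,df_j/f_j$ approximates $\eta(D)$ within $2^{-l+\mathrm{poly}}$, and continued fractions give $\eta(D)$. ∎

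## 3. Reduction to a System with Finite Galois Group

We apply Lemma 1.1 three times. The first step removes the unipotent radical, the second reduces to the normalizer of a torus, and the third removes the torus.

### 3.1. The Unipotent Radical

This is the problem solved in [DW]. We obtain a polynomial bound by fixing an equivariant complement to the exact forms, as in the de Rham theory of relative completions [Ha].

**Proposition 3.1.** *Let $U$ be the unipotent radical of $G$. One can compute in polynomial time its Lie algebra $\mathfrak u$, and a matrix $B_0\in\mathfrak u^\natural$ regular at $x_0$, such that $[A-B_0]$ has a reductive Galois group and a polynomial exponent bound.*

*Proof.* Filter $\mathbb Q^n$ by the powers of the radical of the algebra spanned by $G$. By Lemma 1.4, a small gauge transformation, invertible at $x_0$, puts $A$ in the form $A_{\rm diag}+S$. Here $[A_{\rm diag}]$ is block-diagonal and semisimple. The matrix $S$ lies in the graded algebra $\mathcal N=\bigoplus_{j\ge1}\mathcal N_j$ of strictly block-triangular matrices. We give $\mathcal N$ the connection $\nabla X=X'-[A_{\rm diag},X]$. This module is semisimple, so its eigenring $\mathcal R$ is a semisimple algebra.

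Let $\mathcal O$ be obtained from $\mathbb Q[x]$ by inverting the denominators of $A_{\rm diag}$ and $S$. Let $\mathcal M$ be the $\mathcal R$-module generated by the elements of $\mathcal N(\mathcal O)$ with poles of order at most $b_0$. Lemma 1.3(2) lets us compute $\mathcal M\cap\nabla\mathcal N$. Solving for an equivariant projector gives an $\mathcal R$-stable complement $\mathcal H$ in $\mathcal M$. By Lemma 1.3(3),
$$\mathcal N(\mathcal O)=\mathcal H\oplus\nabla\mathcal N(\mathcal O).$$
This decomposition is graded, because $\mathcal R$ contains the projections on the $\mathcal N_j$.

A matrix $R=\mathrm{Id}+\sum R_j$ transforms $A_{\rm diag}+S$ into $A_{\rm diag}+N$ exactly when
$$N_j+\nabla R_j=S_j+\sum_{0<i<j}(S_iR_{j-i}-R_{j-i}N_i).$$
We solve these equations successively with $N_j\in\mathcal H$. By Lemma 1.3(2), the poles at level $j$ have order at most $j\cdot\mathrm{poly}$. We can therefore use one fixed small linear map to solve all levels. The recursion is homogeneous for the grading, so the bit size at level $j$ is at most $j\cdot\mathrm{poly}$.

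Let $\mathcal U$ be the smallest $\nabla$-stable $\mathbf k$-Lie algebra containing $N$. It has a small basis consisting of iterated brackets of the $\nabla^iN$. Let $U_1$ be the exponential of its fibre at $x_0$. Let $Y_0$ and $L$ be the normalized fundamental matrix and the group of $[A_{\rm diag}]$. The normalized fundamental matrix of $[A_{\rm diag}+N]$ is $Y_0u$, with $u$ a point of $U_1$. In this gauge we thus have $G\subset L\ltimes U_1$, the projection $G\to L$ is onto, and $U=G\cap U_1$.

Suppose $U\ne U_1$. Since $U_1$ is nilpotent, $U'=U[U_1,U_1]$ is a proper subgroup. It is stable under $L$, so it corresponds to a proper $\nabla$-stable ideal $\mathcal U'\subset\mathcal U$. The group $G$ acts on the image $\bar u$ of $u$ in the vector group $U_1/U'$ by affine maps. This action factors through the reductive group $L$, so it has a fixed point $c$. Then $X=\operatorname{Ad}(Y_0)(\bar u-c)$ is Galois invariant, hence rational, and $\nabla X\equiv N\pmod{\mathcal U'}$.

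Let $\pi\in\mathcal R$ be a projector with kernel $\mathcal U'$. Then $\pi N$ is exact and lies in $\mathcal H$, so it is zero. Hence $N\in\mathcal U'$, which contradicts the minimality of $\mathcal U$.

So $U=U_1$. We take for $B_0$ the matrix $N$, conjugated back to the original basis. The system $[A-B_0]$ is gauge equivalent to $[A_{\rm diag}]$ by a small matrix. ∎

From now on, $L\subset G$ is the Galois group of $[A-B_0]$ and $\mathfrak l$ is its Lie algebra. We have $G=LU$.

### 3.2. The Semisimple Part

We use Larsen's conjecture, proved by Guralnick and Tiep [GT, Theorem 1.4] with the classification of finite simple groups. It states that if $\dim V\ge7$ and $\mathcal G$ is $\mathrm{GL}(V)$, $\mathrm O(V)$ or $\mathrm{Sp}(V)$, then no finite subgroup of $\mathcal G$ has the same commutant as $\mathcal G$ on $V^{\otimes4}$.

By Jordan's theorem, there is an absolute constant $j_0\ge8$ which bounds the degrees of all irreducible representations of all finite subgroups of $\mathrm{GL}_{248}(\mathbb C)$. Let $\rho$ be the representation $\mathbb Q^n\oplus\bigoplus_{j\le j_0}\mathfrak{gl}_n^{\otimes j}$. Put
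$$H=\{g\in\mathrm{GL}_n:\rho(g)\in\operatorname{span}\rho(L)\}.$$
This algebraic group contains $L$ and has the same stable subspaces in $\rho$. In particular it is reductive. By Bézout's theorem it has at most $2^{\mathrm{poly}}$ components. Its Lie algebra $\mathfrak h=\{X:d\rho(X)\in\operatorname{span}\rho(L)\}$ is computed by Lemma 1.4.

**Lemma 3.2.** *The algebra $\mathfrak s=[\mathfrak h,\mathfrak h]$ equals $[\mathfrak l,\mathfrak l]$.*

*Proof.* The subspace $\mathfrak l$ is $L$-stable, so it is an ideal of $\mathfrak h$. Suppose that, over $\mathbb C$, a simple ideal $\mathfrak a$ of $\mathfrak h$ is not contained in $\mathfrak l$. Then $L^\circ$ centralizes $\mathfrak a$, and the stabilizer of $\mathfrak a$ in $L$ acts on it through a finite group $\Phi$.

For $1\le j\le j_0$, every $\Phi$-stable subspace of $\mathfrak a^{\otimes j}$ is $\mathfrak a$-stable. Indeed, it is the intersection of $\mathfrak a^{\otimes j}$ with the sum of its $L$-translates.

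If $\dim\mathfrak a\le248$, consider the highest irreducible component of $\mathfrak a^{\otimes j_0}$. It is $\Phi$-stable, hence $\Phi$-irreducible. Its dimension exceeds $j_0$, which is a contradiction.

Otherwise $\mathfrak a$ is classical, with natural module $V$ of dimension greater than $8$. The subgroup $\Phi_0$ of inner automorphisms has index at most two in $\Phi$. A $\Phi_0$-invariant vector of $\mathfrak a^{\otimes8}$ therefore lies in an $\mathfrak a$-module of dimension at most two, and is $\mathfrak a$-invariant. Multiplication maps $\mathfrak a^{\otimes2}$ onto $\operatorname{End}V$. So $\Phi_0$ and $\mathfrak a$ have the same invariants in $\operatorname{End}(V^{\otimes4})$. As $\dim V>8$, these are also the invariants of the corresponding group $\mathcal G$. The preimage of $\Phi_0$ in $[\mathcal G,\mathcal G]$ contradicts the theorem quoted above. ∎

### 3.3. The Torus

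Choose a small $\xi\in\mathfrak h^\natural$ with $\xi(x_0)$ regular semisimple. Let $\mathfrak c^\natural$ be its centralizer in $\mathfrak h^\natural$, with fibre $\mathfrak c$ at $x_0$. There is a unique $B_1\in[\xi,\mathfrak h^\natural]\subset\mathfrak s^\natural$ such that $\nabla\xi+[B_1,\xi]\in\mathfrak c^\natural$, where $\nabla$ is the connection of $[A-B_0]$. This matrix is regular at $x_0$.

Put $A_1=A-B_0-B_1$. Differentiating the relation $[\xi,X]=0$ shows that $\mathfrak c^\natural$ is a submodule for $[A_1]$. So the group $G_1$ of $[A_1]$ normalizes $\mathfrak c$. Its Lie algebra $\mathfrak g_1$ lies in $\mathfrak c$, and $\mathfrak l=\mathfrak s+\mathfrak g_1$ by Lemma 1.1.

Let $\mathfrak z$ be the associative $\mathbf k$-algebra generated by $\mathfrak c^\natural$ and the identity. It is a product of fields. The set $\mathcal X=\operatorname{Hom}_{\mathbf k}(\mathfrak z,\overline{\mathbf k})$ is identified with the set of weights of $\mathfrak c$. Let $m_\chi$ be the multiplicity of a weight $\chi$, and $e_\chi$ its constant projector.

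For each field factor of $\mathfrak z$, choose a basis over that field of the corresponding summand of $\mathbf k^n$. Take it small and such that it remains a basis at $x_0$. Divide the trace of the connection matrix in this basis by the dimension. These elements define $\omega\in\mathfrak z$, regular at $x_0$.

Let $\delta_\chi$ be the determinant of the fundamental matrix on the weight space $\chi$, in these bases. Then $\delta_\chi'/\delta_\chi=m_\chi\chi(\omega)$, and $G_1^\circ$ multiplies $\delta_\chi$ by the character $\chi^{m_\chi}$. By the Galois correspondence, for $a\in\mathbb Q^{\mathcal X}$,
$$\sum a_\chi\chi\ \text{ vanishes on }\mathfrak g_1\iff\sum a_\chi\chi(\omega)\,dx\ \text{ is logarithmic}.\tag{4}$$

The field generated by all the $\chi(\omega)$ may have exponential degree, and we avoid it as follows. The rational matrices $\theta=(\theta_{\chi\psi})$ invariant under $\operatorname{Gal}(\overline{\mathbf k}/\mathbf k)$ act on $\mathfrak z$ by $\chi(\theta z)=\sum_\psi\theta_{\chi\psi}\psi(z)$. A basis of them is given by the maps $z\mapsto(\mathrm{id}\otimes\mathrm{Tr})(\pi\cdot(1\otimes z))$, where $\pi$ runs through the primitive idempotents of $\mathfrak z\otimes_{\mathbf k}\mathfrak z$.

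Proposition 2.1, applied to each factor of $\mathfrak z$, gives the space of those $\theta$ for which $(\theta\omega)\,dx$ is logarithmic. The vectors $a$ satisfying (4) form a Galois-stable space, which is spanned by the rows of an invariant projector. So $\mathfrak g_1^\natural$ is the common kernel of these $\theta$. We have now computed
$$\mathfrak g=\mathfrak u+\mathfrak s+\mathfrak g_1.$$

The algebra $\mathfrak t=(\mathfrak c\cap\mathfrak s)+\mathfrak g_1$ is the Lie algebra of a maximal torus $T$ of $L^\circ$. Let $\Pi:\mathfrak z\to\mathfrak t^\natural$ be the orthogonal projection for the matrix trace form. In the coordinates $\chi$ this form is $\sum m_\chi a_\chi b_\chi$. So $\Pi$ is a small rational matrix with entries at most $n$ in absolute value. Put
$$A_{\rm fin}=A_1-\Pi\omega.$$
Let $W$ be its fundamental matrix with $W(x_0)=\mathrm{Id}$, and let $\Gamma$ be its Galois group.

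**Proposition 3.3.** *The group $\Gamma$ is finite of order at most $2^{\mathrm{poly}}$ and normalizes $\mathfrak c$ and $T$. We have $G=\Gamma G^\circ$, and $W$ is a point of $Z$. The system $[A_{\rm fin}]$ has a polynomial exponent bound.*

*Proof.* Lemma 1.1 gives $\Gamma\subset L$, $G=\Gamma G^\circ$ and $W\in Z$. The spaces $\mathfrak c^\natural$ and $\mathfrak t^\natural$ remain submodules, so $\Gamma$ normalizes $\mathfrak c$ and $T$.

For the new system, $\omega$ is replaced by $(1-\Pi)\omega$. The rows of $1-\Pi$ vanish on $\mathfrak g_1$, so $(1-\Pi)\omega\,dx$ is logarithmic by (4). By Proposition 2.1, there is a small $N\geq1$ such that each $\delta_\chi(W)^N$ lies in $\overline{\mathbb Q}\cdot\chi(\mathfrak z)$. Let $T_H$ be the maximal torus of $H$ with Lie algebra $\mathfrak c$. The group $\Gamma\cap T_H$ fixes the fields $\chi(\mathfrak z)$, so every $\chi^{Nm_\chi}$ is trivial on it. Its index in $\Gamma$ is at most $n!\,[H:H^\circ]$. Hence $|\Gamma|\le2^{\mathrm{poly}}$.

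Fix a point $s$ and a determination $W\in\mathrm{GL}_n(\mathcal K)$. We must bound $\ell(W)$. Write $W=Fu$, where $F$ is the formal matrix of $[A-B_0]$. Multiplying $F$ by a constant element of $L$, we may assume $u\in L^\circ(\mathcal K)$.

Take an Iwasawa decomposition $u=k\,u_+\tau$. Here $\ell(k)=0$, $\tau\in T(\mathcal K)$, and $u_+$ lies in the unipotent radical of a constant Borel subgroup containing $T$. The matrices $We_\chi W^{-1}$ are the idempotents of $\mathfrak z\otimes\mathcal K$, so they have valuation at least $-\mathrm{poly}$. The same then holds for $f_\chi=u_+e_\chi u_+^{-1}$. Since $e_\chi u_+^{\pm1}e_\chi=e_\chi$, we have
$$u_+=\sum f_\chi e_\chi,\qquad u_+^{-1}=\sum e_\chi f_\chi.$$
Thus $W=z\tau$ with $\ell(z)\le\mathrm{poly}$.

Taking determinants on the weight spaces gives
$$v(\delta_\chi(W))/m_\chi=v(\chi(\tau))+O(\mathrm{poly}).$$
The vector on the left consists of the residues of $(1-\Pi)\omega\,dx$, so it lies in $\ker\Pi$. The vector $(v(\chi(\tau)))_\chi$ lies in the image of $\Pi$. Applying $\Pi$ shows that $\ell(\tau)\le\mathrm{poly}$. ∎

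**Remark 3.4.** The matrix $W^{-1}Y$ is a point of $G^\circ$. So $W$ is an algebraic gauge transformation which puts $[A]$ in Kolchin–Kovacic reduced form. Its degree may be exponential, but its differential equation is small.

## 4. The Height of Algebraic Solutions

The conjugates of $W$ are obtained from it by analytic continuation. The following theorem bounds all of them, at every place.

**Theorem 4.1.** *Consider a small system with a polynomial exponent bound and a finite Galois group $\Gamma$ of order at most $2^{\mathrm{poly}}$. Let $W$ be its fundamental matrix with $W(x_0)=\mathrm{Id}$. There is a small $q\in\mathbb Z[x]$, vanishing only at poles of the system, with the following properties.*

1. *The entries of $qW$ and $qW^{-1}$ are integral over $\mathbb Z[x]$.*
2. *All their complex determinations are bounded by $2^{\mathrm{poly}}(1+|x|)^{\mathrm{poly}}$.*

*Proof.* By duality it suffices to treat $W$. A small power $q_0$ of the denominator of the system makes $q_0W^{\pm1}$ integral over $\mathbb Q[x]$, with poles of order $\mathrm{poly}$ at infinity.

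We measure an algebraic function at a finite place $\nu$ by the maximum over the extensions of the Gauss norm. At an infinite place we use the maximum of all determinations on a circle $|x|=R$, where $R=2^{\mathrm{poly}}$ is large. It suffices to prove that the entries of $W$ have norm $\ll1$. Indeed, (1) then follows by considering characteristic polynomials, and (2) follows from the maximum principle.

The commutant of $\Gamma$ is small by Lemma 1.4. The joint eigenspaces of a Cartan subalgebra of it split the system into absolutely irreducible ones. Each is small, over its own number field of degree at most $n$. We may therefore assume that the system is absolutely irreducible, over a small number field $K$.

Fix $\nu$ and choose a $\Gamma$-invariant norm $|\cdot|_*$ on row vectors, either Hermitian or defined by a lattice. Let $\|\cdot\|_*$ be the resulting norm on rows of algebraic functions. Put $\alpha=\max_i\|e_iW\|_*$, where the $e_i$ are the standard rows. We shall prove that every constant row $\lambda$ satisfies
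$$\alpha\,|\lambda|\ll|\lambda|_*,\tag{5}$$
where $|\cdot|$ is the standard norm. This gives $\|e_iW\|\ll1$, as required.

*Step 1: the cover at a finite place.* Let $K_\nu$ be a large finite extension of the completion of $K$, with valuation ring $O$. Let $\pi:\mathcal Y\to\mathbb P^1_O$ be the normalization in $K_\nu(x,W)$. By the reduced fibre theorem [BLR], we may choose $K_\nu$ so that the special fibre of $\mathcal Y$ is reduced.

Above the Gauss norm, the ramification index is then one. The inertia group is thus a $p$-group, where $p$ is the residue characteristic. So each completed extension is an unramified extension followed by extensions of degree $p$ with inseparable residue extension.

In a step of degree $p$, the valuation ring has an orthonormal basis $1,\theta,\dots,\theta^{p-1}$. If $f$ is the minimal polynomial of $\theta$, this gives $|f'(\theta)|\ge|p|$. Now $f'(\theta)$ generates the different, and extending a derivation through the step requires only division by $f'(\theta)$. Over the whole tower we lose at most the factor $|\#\Gamma|_\nu^{-1}$. Hence every $u\in K_\nu(x,W)$ satisfies
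$$\|u'\|\ll\|u\|,\qquad\|u\|\ll\sup_{\|w\|\le1}\|\operatorname{Tr}(wu)\|.\tag{6}$$

*Step 2: polynomial rows.* Let $b=\mathrm{poly}$, and let $s_1,\dots,s_m$ be the rows $x^je_i$ with $j\le b$. We claim that, for all constants $c_l$,
$$\alpha\max_l|c_l|\ll\Big\|\sum c_ls_lW\Big\|_*.\tag{7}$$
The module $M$ of rows is simple with endomorphism ring $K$, and the $s_l$ are independent over $K$. By the Jacobson density theorem, $(s_1,\dots,s_m)$ is a cyclic vector of $M^m$. Its first $nm$ derivatives are therefore a basis. Cramer's rule gives small differential operators $\mathcal L_{l,i}$ such that $\mathcal L_{l,i}(s_kW)$ equals $e_iW$ if $k=l$, and $0$ otherwise.

Apply these operators to $\sigma=\sum c_ls_lW$. At a finite place, (7) follows from (6). At an infinite place, $\log|q_0\sigma|_*$ is single-valued and subharmonic, with growth at most $\mathrm{poly}\cdot\log|x|$. Hence $|\sigma|_*\ll\|\sigma\|_*$ for $R/2\le|x|\le2R$. We take $R$ well beyond the poles of the system and of the operators, and apply Cauchy's estimates.

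*Step 3: proof of (5) at an infinite place.* Let $\Omega$ be $\mathbb C$ minus the poles. The monodromy defines a flat Hermitian bundle on $\Omega$, whose holomorphic sections are the rows $sW$ with $s$ single-valued. We use Hörmander's estimate for this bundle [De]. It says that if $\varphi_{x\bar x}\ge c>0$ for a continuous function $c$, then $\partial u/\partial\bar x=f$ has a solution with
$$\int|u|_*^2e^{-\varphi}\le\int|f|_*^2c^{-1}e^{-\varphi}.$$

Let $|\lambda|_*=1$. Take $\varphi=\log|x-x_0|^2+2\log(1+|x|^2)$. Let $\kappa$ be a cut-off function equal to $1$ near $x_0$ and supported in a disc of radius $2^{-\mathrm{poly}}$ inside $\Omega$. Take $f=(\partial\kappa/\partial\bar x)\lambda$. The singularity of $\varphi$ forces $u(x_0)=0$. So $\sigma=\kappa\lambda-u$ is holomorphic, $\sigma(x_0)=\lambda$, and $\int|\sigma|_*^2(1+|x|^2)^{-3}\ll1$.

The mean value inequality gives $\|\sigma\|_*\ll1$. It also shows that $\sigma$ has at most simple poles at finite points and grows at most like $|x|^3$. So $s=\sigma W^{-1}$ is rational with poles of order $\mathrm{poly}$, and $s(x_0)=\lambda$. Clearing the denominator of $s$ and applying (7) gives (5).

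*Step 4: proof of (5) at a finite place.* Let $V_O$ be the unit lattice of $|\cdot|_*$, and put $\mathcal F=(\pi_*\mathcal O_{\mathcal Y}\otimes V_O)^\Gamma$. Its sections are the integral rows of the form $sW$ with $s$ rational. It is reflexive on a regular surface, so it is a vector bundle.

The generic fibre of $\mathcal F$ has degree at least $-\mathrm{poly}$, as the sections $q_0e_iW$ show. Its special fibre is a sum $\bigoplus\mathcal O(a_i)$ of the same degree, and embeds in a sum of copies of the direct image of the structure sheaf of a reduced curve. A negative line bundle on a reduced projective curve has no nonzero section, so every $a_i\le0$. Hence every $a_i\ge-\mathrm{poly}$. A twist $\mathcal F(\mathrm{poly})$ is therefore generated by its global sections.

Apply (7) to these global sections, after multiplying by $q_0$. Since they generate $\mathcal F$ at the generic point of the special fibre, every rational row $s$ with $\|sW\|_*\le1$ satisfies $\alpha\|s\|\ll1$.

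Now let $\lambda\in V_O$ and $\|w\|\le1$. The rational row $s=\operatorname{Tr}(w\lambda W^{-1})$ satisfies $sW=\sum_\gamma\gamma(w)\lambda\gamma^{-1}$, which has norm at most one. By (6), $\alpha\|\lambda W^{-1}\|\ll1$. The row $q_0\lambda W^{-1}$ is integral over $K_\nu[x]$, so its value above $x_0$ is bounded by its norm. This gives (5). ∎

*Proof of Theorem C.* Only the numerical assertions remain. The elements of $\Gamma$ are the determinations of $W$ at $x_0$, so their norms are at most $2^{\mathrm{poly}}$.

The group $\Gamma$ is generated by the monodromy around the poles of $A_{\rm fin}$. These poles have modulus at most $2^{\mathrm{poly}}$ and are separated by at least $2^{-\mathrm{poly}}$. We can therefore choose generating loops made of $\mathrm{poly}$ steps, each shorter than a quarter of the distance to the poles.

By Theorem 4.1, each local transition matrix is bounded by $2^{\mathrm{poly}}$ on the disc whose radius is half that distance. So $b+\mathrm{poly}$ Taylor coefficients give it to $b$ bits, as in the usual method of numerical continuation [Ho1]. ∎

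The same method evaluates $W^{\pm1}$ in polynomial time at any point of modulus at most one whose distance from the poles is at least $2^{-\mathrm{poly}}$.

## 5. An Algorithm for Testing Identities

### 5.1. A Finite Set of Test Points

Let $N=4n^2d$ and $l_0=3nd$. In weight coordinates, put
$$T_N=\{\exp(2\pi i\,\Pi a/N):a\in\mathbb Z^{\mathcal X}\}\subset T,\qquad\Gamma_1=\Gamma T_N.$$
The group $T_N$ is defined over $\mathbb Q$ and normalized by $\Gamma$. So $\Gamma_1$ is a finite subgroup of $G$, defined over $\mathbb Q$, of order at most $2^{\mathrm{poly}}$.

**Lemma 5.1.** *Let $\varphi$ be a nonzero function on $G^\circ$ given by a polynomial of degree at most $d$ in the matrix entries. At half or more of the points of $T_N$, it vanishes to order at most $l_0$.*

*Proof.* Let $\mathfrak n^\pm$ be the sums of the positive and of the negative root spaces of $\mathfrak l$. The map
$$T\times\mathfrak n^-\times\mathfrak n^+\times\mathfrak u\to G^\circ,\qquad(\tau,X_1,X_2,X_3)\mapsto\tau e^{X_1}e^{X_2}e^{X_3}$$
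is dominant. The pull-back of $\varphi$ is a nonzero polynomial of degree at most $l_0$ in the $X_i$. Let $\psi(\tau)$ be one of its nonzero coefficients. Wherever $\psi(\tau)\ne0$, the order of $\varphi$ at $\tau$ is at most $l_0$.

Let $\Delta$ be the denominator of $\Pi$. The integer matrix $\Delta\Pi$ defines a surjection $\mathbb G_m^{\mathcal X}\to T$, which maps the $N\Delta$-torsion onto $T_N$. Up to a monomial, the pull-back of $\psi$ is a nonzero polynomial of degree at most $2n^2d\Delta$. By the Schwartz–Zippel lemma, it vanishes on at most half of the $N\Delta$-torsion points. ∎

### 5.2. The Order of a Random Conjugate

We now work at the point $s=0$. Let $X_1,\dots,X_r\in\mathcal M_n(\mathbb Z[x])$ be a small basis of $\mathfrak g^\natural$, and put $X_c=\sum c_iX_i$. For $\gamma\in\Gamma_1$, $c\in\{1,\dots,2l_0\}^r$ and $0\le l\le l_0$, define
$$\Phi_{\gamma,c,l}(y)=\frac{\partial^l}{\partial\varepsilon^l}\Big|_{\varepsilon=0}P\big(x,\;W\gamma W^{-1}e^{\varepsilon X_c}y\big).\tag{8}$$
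Changing the determination of $W$ only permutes the $\gamma$. Put $\beta=1/(16(l_0+1))$.

**Proposition 5.2.** *If $P(x,y)=0$, then every $\Phi_{\gamma,c,l}(y)$ is zero. Otherwise, for $(\gamma,c,l)$ chosen uniformly, $v(\Phi_{\gamma,c,l}(y))\le m_0$ with probability at least $2\beta$. Here $m_0=\mathrm{poly}$.*

*Proof.* Write $y=\widehat Yy_0=Fy_0$ as in §1.3. Since $\widehat Y$ is a generic point of $Z$, we have $P(x,y)=0$ if and only if $P$ vanishes on $Zy_0$. The matrix $W\gamma W^{-1}e^{\varepsilon X_c}F$ is a point of $Z$. This proves the first assertion.

Assume $P(x,y)\ne0$. As $G=\Gamma G^\circ$, we may choose the determination of $W$ so that $F=Wu$ with $u\in G^\circ(\mathcal K)$. By Proposition 3.3, $\ell(u)\le\mathrm{poly}$.

*Averaging over $\Gamma$.* The function $g\mapsto P(x,Wgy_0)$ does not vanish at $u$. So it is nonzero at some constant $g_0\in G^\circ(\overline{\mathbb Q})$. The functions $P(x,W\gamma g_0y_0)$, for $\gamma\in\Gamma$, are conjugate over $\overline{\mathbb Q}(x)$. Their product is thus a nonzero rational function. By the exponent bound for $W$, its degree is at most $|\Gamma|\cdot\mathrm{poly}$, and each factor has valuation at least $-\mathrm{poly}$. So at least half of the factors have valuation at most $\mathrm{poly}$. Fix such a $\gamma$.

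*Averaging over $T_N$.* Consider $\varphi(g)=P(x,W\gamma g\,uy_0)$. It is a function of degree at most $d$ on $G^\circ$, with coefficients in $\mathcal K$. Its value at $g_0u^{-1}$ has valuation at most $\mathrm{poly}$, and $\ell(g_0u^{-1})\le\mathrm{poly}$. Hence
$$\varphi=x^m\bar\varphi+\text{higher terms},$$
where $m\le\mathrm{poly}$ and $\bar\varphi$ is a nonzero function of degree at most $d$ with constant coefficients. Apply Lemma 5.1 to $\bar\varphi$. For at least half of the $\tau\in T_N$, there is $l\le l_0$ such that the polynomial
$$X\longmapsto\partial_\varepsilon^l|_{\varepsilon=0}\,\varphi(\tau e^{\varepsilon X})$$
on $\mathfrak g$ has a coefficient of valuation $m$.

*Averaging over $c$.* The value of this polynomial at $X=W^{-1}X_cW$ is $\Phi_{\gamma\tau,c,l}(y)$. A constant basis of $\mathfrak g$ is expressed in the basis $(W^{-1}X_iW)$ with coefficients of valuation at least $-\mathrm{poly}$. So, as a polynomial of degree $l$ in $c$, the function $\Phi_{\gamma\tau,c,l}(y)$ has a coefficient of valuation at most some $m_0=\mathrm{poly}$. By the Schwartz–Zippel lemma, its leading term in $x$ survives for at least half of the $c$.

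The product $\gamma\tau$ is uniform in $\Gamma_1$. The total probability is at least $1/(8(l_0+1))=2\beta$. ∎

### 5.3. From Orders to Absolute Values

**Lemma 5.3.** *Let $\Psi_1,\dots,\Psi_R$ be the roots of a monic polynomial with coefficients in $\mathbb Z[x]$. Suppose that they are bounded by $2^b$, with $b\geq0$, for $|x|\le1$. Let $0<\rho<1$.*

1. *If every $v(\Psi_i)\ge M$, then $|\Psi_i(x)|\le2^b\rho^M$ for $|x|=\rho$.*
2. *Suppose that at least $\beta R$ of the $\Psi_i$ have valuation at most $m$. Choose $i$ uniformly, and $x$ uniformly on $|x|=\rho$. With probability at least $\beta/4$,*
$$|\Psi_i(x)|\ge\theta:=\rho^{4m}2^{-4b-4/\beta}.$$

*Proof.* Part (1) is the maximum principle for $\max_i|\Psi_i(x)/x^M|$.

For (2), let $j\ge\beta R$ be the number of roots of valuation at most $m$. The elementary symmetric function $\sigma_j\in\mathbb Z[x]$ has exactly one term of least valuation. So it is nonzero, and $v(\sigma_j)\le jm$. Its first nonzero coefficient is an integer. By Jensen's formula, the mean of $\log_2|\sigma_j|$ on the circle is at least $jm\log_2\rho$.

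Let $2^bw(x)$ be the $\lceil j/2\rceil$-th largest of the numbers $|\Psi_i(x)|$. Then $w\le1$ and $|\sigma_j|\le2^{R+bj}w^{j/2}$. So the mean of $-\log_2w$ is at most $2(m\log_2(1/\rho)+b+1/\beta)$. By Markov's inequality, $w\ge\theta$ on at least half of the circle. At such a point, at least $\beta R/2$ roots have modulus at least $\theta$. ∎

### 5.4. The Algorithm

Let $y_M$ be the truncation of $y$ modulo $x^M$. It is found by linear algebra. Indeed, by Lemma 1.3(2), a polynomial vector $z$ with $z\equiv y\pmod{x^{E+1}}$ and $v(\nabla z)\ge M+2E+1$ agrees with $y$ modulo $x^M$. There is $m_1=\mathrm{poly}$, independent of $M$, such that
$$v\big(\Phi_{\gamma,c,l}(y_M)-\Phi_{\gamma,c,l}(y)\big)\ge M-m_1.$$

Let $q$ be given by Theorem 4.1 for $[A_{\rm fin}]$. Put $m=m_0+2d\deg q$ and $M=4m+1+m_1$. The elements of $T_N$ are combinations of the small matrices $e_\chi$, with roots of unity as coefficients. So there is a small integer $\kappa\ge1$ such that all the functions
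$$\Psi_{\gamma,c,l}=\kappa\,q^{2d}\,\Phi_{\gamma,c,l}(y_M)$$
are integral over $\mathbb Z[x]$. They are bounded by $2^b$ for $|x|\le1$, with $b=\mathrm{poly}$. Here we use that a circuit of formal degree $d$ has coefficients bounded by $2^{\mathrm{poly}}$.

The set $W\Gamma_1W^{-1}$ is stable under $\operatorname{Gal}(\overline{\mathbf k}/\mathbf k)$. For fixed $(c,l)$, Lemma 5.3 therefore applies to the family $(\Psi_{\gamma,c,l})_{\gamma\in\Gamma_1}$.

In Theorem 4.1, $q$ is the known polynomial $q_0$ times a small integer, which we need not compute. So $\Psi=\kappa_1\Psi^0$, where $\Psi^0=q_0^{2d}\Phi(y_M)$. After increasing $b$, we have $1\le\kappa_1\le2^b$. Choose $\rho=2^{-\mathrm{poly}}$ with $\rho\le2^{-6b-4/\beta-2}$, and such that $A_{\rm fin}$ has no pole in $0<|x|\le2\rho$. Let $\theta$ be as in Lemma 5.3, and put $\theta_0=2^{-b}\theta$.

We sample $\Gamma_1$ with Babai's algorithm [Ba]. Given generators of a group and a bound $2^k$ for its order, it produces a random straight-line program in time polynomial in $k$ and the number of generators. Each group element is the value of this program with probability at least a fixed positive multiple of the uniform probability.

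**Input:** $A$, $E$, the initial coefficients of $y$, and a circuit for $P$.

**Output:** "zero" or "nonzero".

1. Compute $\mathfrak g^\natural$, $A_{\rm fin}$, $\Pi$, $y_M$, and numerical generators of $\Gamma_1$.
2. Repeat the following $O(\beta^{-2})$ times.
   - Choose $c$ and $l$ uniformly, $\gamma\in\Gamma_1$ by Babai's algorithm, and $x$ uniformly on $|x|=\rho$.
   - Compute $\Psi^0_{\gamma,c,l}(x)$ with error at most $\theta_0/8$.
   - If the result exceeds $\theta_0/2$ in modulus, return "nonzero".
3. Return "zero".

*Proof of Theorem A.* Suppose $P(x,y)=0$. Every $\Psi_{\gamma,c,l}$ has valuation at least $4m+1$. By Lemma 5.3(1), $|\Psi^0|\le|\Psi|\le2^b\rho^{4m+1}\le\theta_0/4$ on the circle. The algorithm returns "zero".

Suppose $P(x,y)\ne0$. By Proposition 5.2, with probability at least $\beta$ over $(c,l)$, a fraction at least $\beta$ of the $\Psi_{\gamma,c,l}$ have valuation at most $m$. By Lemma 5.3(2), each round then finds $|\Psi^0|\ge\theta_0$ with probability at least a constant times $\beta^2$. So the algorithm returns "nonzero" with probability at least $1/2$.

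It remains to bound the precision. The intermediate values of the straight-line program lie in $\Gamma_1$, so their norms are at most $2^{\mathrm{poly}}$. Each of its $\mathrm{poly}$ steps therefore loses at most $\mathrm{poly}$ bits. We evaluate (8) by running the circuit on series truncated at order $l_0$ in $\varepsilon$. The intermediate values are at most $2^{\mathrm{poly}}$, by the bound on the formal degree. Finally, Cauchy's estimates show that $\Psi^0$ has derivative at most $2^{\mathrm{poly}}$ on the circle. So only $\mathrm{poly}$ random bits of the argument of $x$ are needed. ∎

## 6. Values of $E$-Functions and Algebraic Independence

We use two results on $E$-functions. By André [An], every $E$-function satisfies a linear differential equation whose only singularities are $0$ and $\infty$. By Beukers [Be, Theorem 1.3], if $\alpha$ is as in Theorem B and $P(y(\alpha))=0$, then there is $Q\in\overline{\mathbb Q}[x,Y_1,\dots,Y_n]$ with $Q(x,y(x))=0$ and $Q(\alpha,\cdot)=P$. His statement is for homogeneous relations, and the general case follows by adjoining the function $1$.

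*Proof of Theorem B.* Rescale $x$ so that $\alpha=1$, and take $x_0=1$. Write $y=Fy_0=Wuy_0$ as in §5.2.

We first show that $P(y(1))=0$ if and only if $P$ vanishes on the orbit $Gy_0$. If $P(y(1))=0$, the lifted relation $Q$ vanishes on $Zy_0$. So $Q(x,Ygy_0)=0$ for all $g\in G$, and we set $x=1$. Conversely, if $P$ vanishes on $Gy_0$, then $P(W^{-1}y)=0$ for every determination of $W$. Since $y$ is entire, analytic continuation to $x=1$ gives $P(y(1))=0$.

Next we show that $Gy_0=G^\circ y_0$. By André's theorem, an algebraic element of $\overline{\mathbb Q}(x,y)$ is unramified outside $0$ and $\infty$. So it lies in some field $\overline{\mathbb Q}(x^{1/j})$. It is also a Laurent series in $x$, so it is rational. The closure of $Zy_0$ is therefore geometrically irreducible. Hence $Gy_0$ is irreducible, and is a single $G^\circ$-orbit.

Now run the algorithm of §5.4 with $\gamma W^{-1}$ in place of $W\gamma W^{-1}$ in (8). If $P$ vanishes on $Gy_0$, all the $\Phi_{\gamma,c,l}(y)$ vanish. Otherwise, for every $\gamma\in\Gamma$, the function $g\mapsto P(\gamma gy_0)$ takes a nonzero constant value on $G^\circ(\overline{\mathbb Q})$. This replaces the averaging over $\Gamma$ in Proposition 5.2, and the rest of that proof is unchanged. The set $\Gamma_1W^{-1}$ is Galois stable and satisfies the same integrality and size bounds. So §5.4 applies. ∎

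**Corollary 6.1.** *Given $A$, $E$, $y$ and circuits for $P_1,\dots,P_k$, the transcendence degree of $\mathbf k(P_1(x,y),\dots,P_k(x,y))$ over $\mathbf k$ can be computed in randomized polynomial time.*

*Proof.* The point $y$ is generic in $Zy_0$, and the tangent space there is spanned by the vectors $X_jy$. The transcendence degree is therefore the rank of the matrix with entries $(\partial P_i/\partial Y)(x,y)\,X_jy$. The rank is found by testing polynomially many bordered minors. These have division-free circuits of polynomial size and degree, so Theorem A applies. ∎

**Remark 6.2.** Suppose that the data are defined over a number field $K$, given as part of the input. The coordinates of $y$ in a $\mathbb Q$-basis of $K$ satisfy a system of dimension $n[K:\mathbb Q]$ over $\mathbf k$. This system is the direct sum of the conjugates of $[A]$, up to a constant change of basis, so it has the same exponent bound. Testing the coordinates of $P(x,y)$ extends Theorem A to $K$. Theorem B extends in the same way, for $\alpha\in K^*$, after rescaling $\alpha$ to $1$.
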